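\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{question}[equation]{Question}
\newtheorem*{thmA}{Theorem \ref{thm:main1}}
\newtheorem*{thmB}{Theorem \ref{thm:main2}}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exa}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newtheorem{nota}[equation]{Notation}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\bar{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Af}{\mathbb{A}_{\mathrm f}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\bn}{\mathbf{n}}
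\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{De Rham--Betti classes on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(G,X)$ be a Shimura datum with $G$ adjoint, and let $\g$ be the Lie algebra of $G$. A point $x\in X$ puts a Hodge structure of weight $0$ on $\g$. We call $x$ \emph{algebraic} if its image in the Shimura variety is defined over $\Qb$. In that case $\g_\CC$ is the fibre of a vector bundle over $\Qb$ at a $\Qb$-point, so it carries a second $\Qb$-structure $\g_\dR(x)$. The coordinates of an element of $\g$ in a basis of $\g_\dR(x)$ are its \emph{periods}, and an element whose periods are all algebraic is a \emph{de Rham--Betti class}. Every Hodge class is of this kind, which leads to the following problem.

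\begin{question}
Is every de Rham--Betti class in $\g$ a Hodge class? Do the two rational structures on the Lie algebra $\g_\CC$ determine its Hodge structure?
\end{question}

The Hodge structure $\g$ is expected to come from a motive \cite{deligne1979}, and then a positive answer is predicted by the weak form of Grothendieck's period conjecture known as the de Rham--Betti conjecture \cite[\S7.5]{andre}. If $(G,X)$ is of abelian type, the first part is known. There $\g$ consists of endomorphisms of $\mathrm H^1$ of an abelian variety, and the result follows from W\"ustholz's analytic subgroup theorem \cite{wustholz}, which extends Schneider's work on abelian integrals \cite{schneider}. See Andr\'e \cite[\S7.5]{andre} and Bost--Charles \cite{bostcharles} for this deduction, and Kreutz--Shen--Vial \cite{ksv} for further results on abelian and hyperk\"ahler varieties. These arguments rest on the exponential map of a commutative algebraic group. No such group is attached to the data of type $E_6$ or $E_7$, or to the data of type $D$ that are not of abelian type, and for these the question has, to our knowledge, remained open.

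We answer both parts for all Shimura data. The first main result is an isogeny theorem.

\begin{thmA}
For $i=1,2$, let $(G_i,X_i)$ be an adjoint Shimura datum and let $x_i\in X_i$ be algebraic. Let $\alpha\colon\g_1\to\g_2$ be an isomorphism of Lie algebras over $\Q$. Then $\alpha_\CC$ maps $\g_{1,\dR}(x_1)$ to $\g_{2,\dR}(x_2)$ if and only if $\alpha$ is an isomorphism of Hodge structures.
\end{thmA}

No compatibility with the Hodge filtrations is assumed. Applying this to inner automorphisms gives the second main result.

\begin{thmB}
Let $(G,X)$ be an adjoint Shimura datum and let $x\in X$ be algebraic. Then the de Rham--Betti classes in $\g$ are exactly the Hodge classes.
\end{thmB}

For instance, at a Hodge generic algebraic point of a Shimura variety of type $E_7$, every nonzero element of $\g$ has a transcendental period. We also obtain a characterisation of special points by their periods (Corollary \ref{cor:special}), and we reduce the de Rham--Betti conjecture for adjoint data to the $\Q$-simple case (Corollary \ref{cor:product}).

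The proof uses neither abelian varieties nor cusps. We apply the method of Schneider--Lang and Bombieri \cite{bombieri} to the leaves of a foliation, in the spirit of \cite{bost}. The leaves are uniformised by subsets of a bounded domain, so the usual Schwarz lemma on large balls is not available. Instead we find many algebraic points in a ball of fixed size. The mechanism can be seen on the modular curve $X_0(M)$. It has a degeneracy map to $X(1)$ for each divisor of $M$, and the fibre of each of these over a given rational point is a Galois stable set whose size is comparable to the area of $X_0(M)$. The union of these fibres therefore has density comparable to the number of divisors of $M$, while its points have height $O(\log M)$. For suitable $M$ the density exceeds any given power of the height. Hecke translates of controlled height have been used in other ways in \cite{bdgp} and \cite{bsy}.

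In section \ref{s:shimura} we recall the de Rham structure on a Shimura variety. In section \ref{s:foliation} we construct the foliation and study its algebraic leaves, and in section \ref{s:hecke} we construct the algebraic points. Section \ref{s:schwarz} contains the Schwarz lemma that we need, and section \ref{s:distribution} shows that enough of our points satisfy its hypothesis. The two theorems are proved in section \ref{s:proof}.

\section{Shimura varieties and de Rham structures} \label{s:shimura}

Throughout, $\Qb$ is the algebraic closure of $\Q$ in $\CC$, and $\mathbb S$ is the Deligne torus. Shimura data satisfy the axioms of \cite[2.1.1]{deligne1979}. In particular, if $(G,X)$ is an adjoint datum, then no $\Q$-simple factor of $G$ is compact over $\R$.

Let $(G,X)$ be adjoint, let $X\subset\check X$ be the Borel embedding into the flag variety, and let $K\subset G(\Af)$ be a neat compact open subgroup. The \emph{standard principal bundle} on the Shimura variety $\Sh_K(G,X)$ is
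\[
\mathcal P_K=G(\Q)\backslash X\times G(\CC)\times G(\Af)/K .
\]
It has a flat connection, whose horizontal leaves are obtained by fixing the last two coordinates, and a $G$-equivariant map $\gamma\colon\mathcal P_K\to\check X$ given by $[z,c,a]\mapsto c^{-1}z$.

\begin{thm} \label{thm:canonical}
\emph{(See \cite{harris} and \cite[Ch.~II, \S5; Ch.~III, \S\S3--5]{milne}.)}
The varieties $\Sh_K(G,X)$ and the $G$-torsors $\mathcal P_K$ have canonical models over the reflex field. The connection, the map $\gamma$, and the action of $G(\Af)$ on the tower $(\mathcal P_K)_K$ are algebraic and defined over this field, and the connection has regular singularities. The models are functorial in $(G,X)$. \qed
\end{thm}

Let $\mathcal V$ be the flat vector bundle associated with $\mathcal P_K$ and the adjoint representation. It underlies a polarisable variation of integral Hodge structures, and its fibre at $[x,1]$ is $\g_\CC$ with the Hodge structure $\Ad\circ x$.

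\begin{defn}
A point $x\in X$ is \emph{algebraic} if $[x,1]\in\Sh_K(G,X)(\Qb)$. For such $x$, let $\g_\dR(x)\subset\g_\CC$ be the set of $\Qb$-points of the fibre of $\mathcal V$ at $[x,1]$. A \emph{de Rham--Betti class} is an element of $\g\cap\g_\dR(x)$.
\end{defn}

These notions do not depend on $K$. The $\Qb$-points of the fibre $G(\CC)$ of $\mathcal P_K$ at $[x,1]$ form a coset $cG(\Qb)$. We call its elements \emph{period points} of $x$. For each period point $c$ we have
\begin{equation} \label{eq:period}
\g_\dR(x)=\Ad(c)\,\g_{\Qb}.
\end{equation}

\begin{exa}
If $G=\mathrm{PGL}_2$, then an algebraic point corresponds to an elliptic curve $A$ over $\Qb$. The Lie algebras $\g$ and $\g_\dR(x)$ consist of the endomorphisms of trace zero of $\mathrm H^1(A(\CC),\Q)$ and of $\mathrm H^1_\dR(A/\Qb)$, respectively.
\end{exa}

\begin{thm} \label{thm:main1}
For $i=1,2$, let $(G_i,X_i)$ be an adjoint Shimura datum and let $x_i\in X_i$ be algebraic. Let $\alpha\colon\g_1\to\g_2$ be an isomorphism of Lie algebras over $\Q$. Then $\alpha_\CC$ maps $\g_{1,\dR}(x_1)$ to $\g_{2,\dR}(x_2)$ if and only if $\alpha$ is an isomorphism of Hodge structures.
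\end{thm}

As the groups are adjoint, $\alpha$ comes from an isomorphism $\alpha\colon G_1\to G_2$, and it respects the Hodge structures precisely when $\alpha\circ x_1=x_2$. In that case $\alpha$ is an isomorphism of Shimura data, so it respects the de Rham structures by functoriality. For the converse we identify $G_2$ with $G_1$ by means of $\alpha$. What remains to be shown is the following.

\begin{prop} \label{prop:main}
Let $(G,X_1)$ and $(G,X_2)$ be Shimura data with the same nontrivial adjoint group, and let $x_i\in X_i$ be algebraic. If $\g_\dR(x_1)=\g_\dR(x_2)$, then $x_1=x_2$ as homomorphisms $\mathbb S\to G_\R$.
\end{prop}

The proof has three steps:
\begin{enumerate}
\item We regard the identity of $\g_\CC$ as a $\Qb$-point of a foliated variety. If $x_1\ne x_2$, the leaves through its Hecke translates are not algebraic (Proposition \ref{prop:leaf}).
\item We find a Galois stable set of such translates, of height $O(n)$, which is spread along the leaves at scale $n^{-2}$ (Lemma \ref{lem:height} and Proposition \ref{prop:core}).
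\item We construct a polynomial that vanishes to high order along the leaves at these points, and show that its first nonzero derivative is too small to be a nonzero algebraic number (section \ref{ss:aux}).
\end{enumerate}

\section{The foliation} \label{s:foliation}

\begin{nota} \label{not:setup}
Until the end of section \ref{ss:aux} we keep the hypotheses of Proposition \ref{prop:main}, and we fix:
\begin{itemize}
\itemsep0em
\item the integers $D=\dim G$ and $R=2D+1$;
\item the simply connected cover $\tilde G\to G$, which we omit from the notation when an element of $\tilde G$ acts through $G$;
\item distinct primes $\ell_1,\dots,\ell_R$ at which $G$ is split;
\item for each $i$, a regular cocharacter $\lambda_i$ of a split maximal torus of $\tilde G_{\Q_{\ell_i}}$, and for $b\in\Z^R$ the element $a_b=\prod_i\lambda_i(\ell_i)^{b_i}$ of $\tilde G(\Af)$;
\item a neat compact open subgroup $K=\prod_\ell K_\ell$ of $G(\Af)$, such that each $K_{\ell_i}$ is a proper principal congruence subgroup of a Chevalley model adapted to the chosen torus, and the preimage $\tilde K$ of $K$ in $\tilde G(\Af)$;
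\item the varieties $S_i=\Sh_K(G,X_i)$, with their bundles $\mathcal P_i$ and $\mathcal V_i$ and their maps $\gamma_i$.
\end{itemize}
\end{nota}

\subsection{Construction}

The diagonal action of $G(\CC)$ on $\check X_1\times\check X_2$ has finitely many orbits, all defined over $\Qb$. Let $\Omega$ be the orbit of $(x_1,x_2)$, and let $d=\dim\Omega$. Define
\[
W=(\gamma_1\times\gamma_2)^{-1}(\Omega)/G\ \subset\ (\mathcal P_1\times\mathcal P_2)/G .
\]
Since $G$ is adjoint, $W$ is a locally closed subvariety of the total space of the bundle $\Hom(\mathcal V_1,\mathcal V_2)$ on $S_1\times S_2$. Its complex points are the classes $[z_1,z_2,\varphi,h_1,h_2]$ with
\[
z_i\in X_i,\qquad \varphi\in G(\CC),\qquad h_i\in G(\Af)/K,\qquad (z_1,\varphi^{-1}z_2)\in\Omega .
\]
The classes are taken for the action of $G(\Q)^2$, where $(q_1,q_2)$ acts on $z_i$ and $h_i$ through $q_i$ and sends $\varphi$ to $q_2\varphi q_1^{-1}$.

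The map $\gamma_1\times\gamma_2$ is a local isomorphism on each horizontal leaf. Hence $W$ is smooth, and its horizontal tangent vectors form an integrable algebraic subbundle $\mathcal F\subset TW$ of rank $d$. Locally, a leaf of $\mathcal F$ is obtained by fixing $\varphi$, $h_1$ and $h_2$. For $h_1,h_2\in G(\Af)$ we put
\[
p(h_1,h_2)=[x_1,x_2,1,h_1,h_2]\in W(\CC).
\]
The hypothesis $\g_\dR(x_1)=\g_\dR(x_2)$ says that $p(1,1)$ is a $\Qb$-point. We fix a number field $E\subset\CC$, containing both reflex fields, over which $\Omega$ and $p(1,1)$ are defined. Then $W$ and $\mathcal F$ are defined over $E$. We also fix a locally closed embedding $W\subset\mathbb P^r_E$, with coordinates $t_0,\dots,t_r$, and we write $\hgt$ for the absolute logarithmic Weil height. Galois orbits are always taken over $E$.

\subsection{Orders of vanishing}

Let $\hat W\subset\mathbb A^{r+1}\setminus\{0\}$ be the cone over $W$. It is foliated by the cones over the leaves of $\mathcal F$.

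\begin{lem} \label{lem:fields}
There are vector fields $\partial_1,\dots,\partial_s$ on $\mathbb A^{r+1}$, whose coefficients are forms of a common degree over $\mathcal O_E$, that span the tangent space to the foliation at every point of $\hat W$.
\end{lem}

\begin{proof}
By the Euler sequence, the foliation of $\hat W$ corresponds to a subbundle of $\mathcal O_W(1)^{r+1}$. Extend it to a coherent subsheaf of $\mathcal O(1)^{r+1}$ on the closure of $W$. A large twist of this subsheaf is generated by global sections, and these are restrictions of tuples of forms. Now clear denominators.
\end{proof}

For a form $F\in\CC[t_0,\dots,t_r]$ and $p\in W(\CC)$, let $\ord_pF$ be the order of vanishing of $F$ on the germ of the leaf at $p$. For a word $I=(i_1,\dots,i_T)$ write $|I|=T$ and $\partial^I=\partial_{i_1}\cdots\partial_{i_T}$. Then $\ord_pF$ is the least $|I|$ for which the form $\partial^IF$ does not vanish at $p$. In particular, if $F$ has rational coefficients, then $\ord_pF$ is constant on Galois orbits.

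Let $\|F\|$ be the sum of the absolute values of the coefficients of $F$. Suppose that $F$ has integer coefficients and degree $k\geq1$. Then $\partial^IF$ has coefficients in $\mathcal O_E$, and induction on $T=|I|$ gives
\begin{equation} \label{eq:derivative}
\deg\partial^IF\le k+O(T),\qquad \log\|\sigma(\partial^IF)\|\le\log\|F\|+O\big(T\log(k+T+1)\big)
\end{equation}
for each embedding $\sigma\colon E\to\CC$.

\begin{lem} \label{lem:mult}
If $F$ has degree $k\ge1$ and $\ord_pF$ is finite, then $\ord_pF=O(k^{2r+2})$, uniformly in $p$ and $F$.
\end{lem}

\begin{proof}
We use the theorem of Gabrielov \cite{gabrielov}: on a trajectory of a polynomial vector field on $\CC^{N}$ through a nonsingular point, a polynomial of degree $k$ vanishes either identically or to order $O(k^{2N})$, where the constant depends only on $N$ and on the degree of the field. Choose $\hat p\in\hat W$ over $p$. If $\ord_pF$ exceeds this bound for $N=r+1$, then $F$ vanishes on the trajectory through $\hat p$ of every field $\sum c_i\partial_i$ with $c\in\CC^s$. The map $c\mapsto\exp(\sum c_i\partial_i)\hat p$ is a submersion at $c=0$ onto the leaf of $\hat p$. So $F$ vanishes on the germ of this leaf.
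\end{proof}

\subsection{Algebraic leaves}

\begin{prop} \label{prop:leaf}
Let $h_1,h_2\in G(\Af)$. If the Zariski closure of the germ of the leaf at $p(h_1,h_2)$ has dimension $d$, then $x_1=x_2$.
\end{prop}

\begin{proof}
Let $V\subset W_\CC$ be this closure. Its ideal is stable under the $\partial_i$, so $V$ is a union of leaves. As $\dim V=d$, it follows that $V$ is smooth with tangent bundle $\mathcal F|_V$. The tautological section of the pullback of $\Hom(\mathcal V_1,\mathcal V_2)$ to $V$ is therefore flat. By the theorem of the fixed part \cite[Thm.~7.22]{schmid}, the Hodge components of a global flat section of a polarisable variation of integral Hodge structures on a smooth algebraic variety are flat. Hence the Hodge components of $\mathrm{id}\in\Hom(\g,\g)_\CC$, for the Hodge structure given by $x_1$ and $x_2$, are invariant under the monodromy of $V$.

The map $u\mapsto[ux_1,ux_2,1,h_1,h_2]$ from the identity component $G(\R)^+$ to $W(\CC)$ is real analytic and sends a neighbourhood of $1$ into $V$. So its image lies in $V$. Let
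\[
\Gamma=G(\Q)\cap G(\R)^+\cap h_1Kh_1^{-1}\cap h_2Kh_2^{-1}.
\]
A path from $1$ to $q\in\Gamma$ maps to a loop in $V$ whose monodromy is conjugation by $\Ad(q)^{\pm1}$. By Borel's density theorem $\Gamma$ is Zariski dense in $G$. Thus the Hodge components of $\mathrm{id}$ commute with $\Ad(G)$. For $z\in\mathbb S(\R)$, the operator $\Ad(x_2(z)x_1(z)^{-1})$ is a linear combination of these components. It follows that $x_2(z)x_1(z)^{-1}$ is central in $G$, and hence trivial.
\end{proof}

\section{Hecke translates} \label{s:hecke}

From now on $n$ is a large integer, and all implied constants are independent of $n$. Let $\bn=(n,\dots,n)\in\Z^R$ and $\mathcal B=\{0,\dots,n\}^R$. For $b\in\mathcal B$ consider the finite set
\[
H_b=(Ka_bK/K)\times(Ka_{b-\bn}K/K).
\]
Let $Z\subset W(\CC)$ be the set of points $p(h_1,h_2)$ with $(h_1,h_2)\in H_b$ for some $b\in\mathcal B$. Let $\mu$ be the probability measure on $Z$ obtained by choosing first $b\in\mathcal B$ and then an element of $H_b$, both uniformly. The function $a\mapsto\#(KaK/K)$ is submultiplicative, so
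\begin{equation} \label{eq:size}
\log\#Z=O(n).
\end{equation}

\subsection{Galois orbits and diagonal orbits}

\begin{lem} \label{lem:galois}
The set $Z$ consists of $\Qb$-points, and $Z$ and $\mu$ are invariant under $\Gal(\Qb/E)$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:canonical}, the varieties $W$ for varying levels form a tower over $E$ on which $G(\Af)^2$ acts over $E$. The points of the tower above the $E$-point $p(1,1)$ form one orbit under $K\times K$. So for $\sigma\in\mathrm{Aut}(\CC/E)$ there are $k_1,k_2\in K$ such that $\sigma\,p(h_1,h_2)=p(k_1h_1,k_2h_2)$ for all $h_1,h_2$. Left multiplication by $(k_1,k_2)$ permutes each $H_b$. In particular the points of $Z$ have finite orbits, so they are algebraic.
\end{proof}

Galois conjugation may move $h_1$ and $h_2$ independently of each other. The next lemma says that the diagonal action already accounts for this. It is the reason that all $b\in\mathcal B$ contribute points to the same leaves.

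\begin{lem} \label{lem:diagonal}
For every $b\in\mathcal B$, the diagonal action of $\tilde K$ on $H_b$ is transitive.
\end{lem}

\begin{proof}
The Iwahori factorisations of the groups $K_{\ell_i}$ give $K=U^+U^-K^0$. Here $K^0$ is a subgroup commuting with all $a_b$, and $U^\pm$ are subgroups of the unipotent radicals of opposite Borel subgroups, labelled so that
\[
a_b^{-1}U^+a_b\subset U^+\quad\text{and}\quad a_bU^-a_b^{-1}\subset U^-\qquad\text{for all }b\in\Z_{\ge0}^R .
\]
The groups $U^\pm$ lift to $\tilde K$. Let $k_1,k_2\in K$, and write $k_1^{-1}k_2=uv$ with $u\in U^+$ and $v\in U^-K^0$. Put $k=k_1u=k_2v^{-1}$. Both $b$ and $\bn-b$ have nonnegative entries, so
\[
ka_bK=k_1a_bK\qquad\text{and}\qquad ka_{b-\bn}K=k_2a_{b-\bn}K .
\]
These cosets do not change if $k$ is multiplied on the right by an element of $K^0$. We may thus take $k\in U^+U^-$, and then $k$ lifts to $\tilde K$.
\end{proof}

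\subsection{Heights}

\begin{lem} \label{lem:height}
For all $p\in Z$ one has $\hgt(p)=O(n)$.
\end{lem}

\begin{proof}
We may enlarge $E$ for this proof. Choose a smooth projective compactification $\bar S_i$ of $S_i$ with normal crossings boundary. The local monodromy of $\mathcal V_i$ is quasi-unipotent, hence unipotent because $K$ is neat. Let $\bar{\mathcal V}_i$ be the unique logarithmic extension with nilpotent residues \cite[II.5.2]{deligne1970}. At each place $v$ of $E$ choose a bounded norm on $\bar{\mathcal V}_i$, coming from one integral model for almost all $v$. Let $\hgt_i$ be a height on the Baily--Borel compactification of $S_i$, for the ample line bundle that extends a power of the canonical bundle \cite{bailyborel}.

Let $a$ be one of the $2R$ elements $\lambda_j(\ell_j)^{\pm1}$. The Hecke correspondence $T_a=\Sh_{K\cap aKa^{-1}}(G,X_i)$ has two finite \'etale maps to $S_i$, which send $[z,h]$ to $[z,h]$ and to $[z,ha]$. They extend to the Baily--Borel compactifications, and the two pullbacks of the ample line bundle agree. Hence $\hgt_i$ changes by $O(1)$ under $T_a$. The correspondence also carries a flat isomorphism between the two pullbacks of $\mathcal V_i$, given by the identity of $\g_\CC$. Choose a normal crossings compactification of $T_a$ on which both maps extend to maps to $\bar S_i$. The two pullbacks of $\bar{\mathcal V}_i$ are logarithmic extensions with nilpotent residues, so the isomorphism extends to them. It therefore changes the $v$-adic norms by at most a factor $c_v$, where $c_v=1$ for almost all $v$.

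A point $p\in Z$ consists of points $s_i\in S_i$ and a linear map $\varphi\colon\mathcal V_{1,s_1}\to\mathcal V_{2,s_2}$. It is obtained from $p(1,1)$ by applying $Rn$ of these correspondences. Hence $\hgt_1(s_1)$, $\hgt_2(s_2)$, and the sum of the $\log^+\|\varphi\|_v$, normalised as for absolute heights, are all $O(n)$. On a quasi-projective variety, the heights for any two locally closed projective embeddings are bounded by linear functions of each other. So the ample heights of $s_i$ on $\bar S_i$ are $O(n)$, and then so is an ample height of $p$ on the projective completion of the bundle $\Hom(\bar{\mathcal V}_1,\bar{\mathcal V}_2)$. The same comparison, applied to $W$, gives the lemma.
\end{proof}

\section{A Schwarz lemma} \label{s:schwarz}

The aim of this section is to bound a holomorphic function whose zeros are spread over a positive proportion of a real cube. Schwarz lemmas for well distributed zeros go back to Bombieri--Lang \cite{bombierilang} and Moreau \cite{moreau}. Passing from simple to multiple zeros by $L^2$-estimates is an idea of Bombieri, Skoda and Waldschmidt; see \cite[Ch.~7]{waldschmidt}.

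Let $\Delta(\rho)\subset\CC^D$ be the open polydisc of radius $\rho$ around $0$, and let $Q=[-1,1]^D$. Given $m\geq 1$, divide $Q$ into $m^D$ equal cubes, called \emph{cells}, assigning each boundary point to one of them. We call a subset of $Q$ \emph{$m$-spread} if it meets at least $m^D/128$ cells.

\begin{lem} \label{lem:simple}
There are $\rho>4$ and $\varepsilon>0$, depending only on $D$, such that the following holds for large $m$. If $g$ is holomorphic on $\Delta(\rho)$, satisfies $|g|\le1$, and vanishes on an $m$-spread set, then $|g|\le e^{-\varepsilon m}$ on $\Delta(2)$.
\end{lem}

\begin{proof}
Let $L=\lceil\varepsilon m\rceil$, and let $q$ be the sum of the terms of degree less than $L$ in the Taylor series of $g$. The homogeneous part of degree $i$ is bounded by $(2/\rho)^i$ on $\Delta(2)$. Hence $|g-q|\le\eta$ on $\Delta(2)$, where $\eta=2(2/\rho)^L$.

We claim that for small $\varepsilon$ we have $|q|\le\eta$ on a subset of $Q$ of relative volume at least $1/256$. This is clear if the real polynomial $|q|^2-\eta^2$ on $\R^D$ is zero. Otherwise we apply Wongkew's theorem \cite{wongkew}: inside a fixed ball, the $\tau$-neighbourhood of the zero set of a nonzero real polynomial of degree at most $2L$ has volume $O(\sum_{i=1}^D(L\tau)^i)$. Take $\tau=2\sqrt D/m$. For small $\varepsilon$ and large $m$ we find that at most $m^D/256$ cells meet the set $|q|=\eta$. Every other cell that contains a zero of $g$ satisfies $|q|<\eta$ throughout, by connectedness. This proves the claim.

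By the Remez inequality of Brudnyi--Ganzburg \cite{brudnyi}, a real polynomial of degree at most $L$ that is bounded by $\eta$ on a subset of $Q$ of relative volume $\delta$ is bounded by $(4D/\delta)^L\eta$ on $Q$. Apply this to the real and imaginary parts of $q$. Bernstein's inequality for the growth of a polynomial outside an interval, applied in each variable, costs a further factor $5^{DL}$ on $\Delta(2)$. Thus $|g|\le C^L\eta$ on $\Delta(2)$, where $C\geq 1$ depends only on $D$. For $\rho=4eC$ this is at most $e^{-L}$.
\end{proof}

We fix such $\rho$ and $\varepsilon$.

\begin{prop} \label{prop:schwarz}
Let $m$ be large in terms of $D$, and let $T\ge1$. Let $f$ be holomorphic on $\Delta(2\rho)$ with $|f|\le1$, and suppose that $f$ vanishes to order at least $T$ at each point of an $m$-spread set. Then $|f|\le e^{-\varepsilon mT/(2D)}$ on $\Delta(2)$.
\end{prop}

\begin{proof}
Let $w_0\in\Delta(2)$ with $f(w_0)\ne0$, and consider the plurisubharmonic function $\psi=(2D/T)\log|f|$. By the Ohsawa--Takegoshi theorem \cite{ot} for extension from a point, there is a holomorphic function $g$ on $\Delta(2\rho)$ with
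\[
g(w_0)=1,\qquad \int_{\Delta(2\rho)}|g|^2e^{-\psi}\le Ce^{-\psi(w_0)},
\]
where $C$ depends only on $D$ and $\rho$. Near a zero $w_1$ of $f$ of order at least $T$, the weight $e^{-\psi}$ is bounded below by a positive multiple of $|w-w_1|^{-2D}$, which is not integrable. So $g(w_1)=0$. Since $\psi\le0$, the mean value inequality gives $|g|\le C'|f(w_0)|^{-D/T}$ on $\Delta(\rho)$. Now Lemma \ref{lem:simple} yields $1\le C'e^{-\varepsilon m}|f(w_0)|^{-D/T}$, which proves the result once $e^{\varepsilon m/2}\ge C'$.
\end{proof}

\section{Distribution along the leaves} \label{s:distribution}

In this section we put $m=n^2$. We will find a Galois stable subset of $Z$ that is $m$-spread in the leaves near many points of each of its Galois orbits.

\subsection{Parametrising the leaves}

Let $Y=\tilde G(\Q)\backslash\tilde G(\mathbb A)$, with its invariant probability measure. Fix a compact set $B\subset Y$ whose complement has measure at most $1/256$. Choose a basis $\xi_1,\dots,\xi_D$ of $\g_\R$, and put $e(w)=\exp(\sum w_i\xi_i)\in\tilde G(\CC)$. If $y,y'\in Y$ are represented by $(u,h)$ and $(u',h')$ in $\tilde G(\R)\times\tilde G(\Af)$, we define
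\[
J_{y,y'}(w)=\big[\,ue(w)x_1,\ u'e(w)x_2,\ u'u^{-1},\ h,\ h'\,\big]\in W(\CC)
\]
for all $w\in\CC^D$ such that $e(w)x_i\in X_i$ for $i=1,2$. This does not depend on the representatives. It is continuous in $(y,y',w)$ and holomorphic in $w$, and for $w$ near $0$ it is a submersion into a leaf of $\mathcal F$. As $B$ is compact, we can scale the $\xi_i$ down, independently of $n$, so that the following conditions hold:
\begin{enumerate}
\item[(a)] For $y,y'\in B$, the map $J_{y,y'}$ is defined and is a submersion into a leaf on a neighbourhood of the closure of $\Delta(2\rho)$. On this closure it has a holomorphic lift $\hat J_{y,y'}$ to $\hat W$ with one coordinate equal to $1$ and all coordinates bounded by $2$.
\item[(b)] The map $Q\times\tilde K\to Y$ that sends $(w,k)$ to the class of $(e(w)^{-1},k)$ is injective.
\item[(c)] The density on $Q$ of the pullback of Haar measure under $e$ varies by at most a factor $2$.
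\end{enumerate}

\begin{prop} \label{prop:core}
For large $n$ there is a nonempty Galois stable subset $Z'\subset Z$ with the following property. Let $O\subset Z'$ be a Galois orbit. Then for at least a quarter of the points $p\in O$ there are $y,y'\in B$ such that $p\in J_{y,y'}(Q)$ and such that $\{w\in Q:J_{y,y'}(w)\in Z'\}$ is $m$-spread.
\end{prop}

\subsection{Counting incidences}

The proof of Proposition \ref{prop:core} uses the following consequence of property $(\tau)$. The group $\tilde G(\mathbb A)$ acts on $L^2(Y)$ by right translation.

\begin{thm} \label{thm:tau}
\emph{(See \cite{clozel}, \cite{chh} and \cite[\S4]{emmv}.)}
Let $\ell$ be a prime at which $\tilde G$ is split, let $\lambda$ be a regular cocharacter of $\tilde G_{\Q_\ell}$, and let $U\subset\tilde G(\Q_\ell)$ be a compact open subgroup. There are $C>0$ and $0<\theta<1$ such that
\[
|\langle\lambda(\ell)^jf,f'\rangle|\le C\theta^{|j|}\|f\|_2\|f'\|_2
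\]
for all $j\in\Z$ and all $U$-invariant $f,f'\in L^2(Y)$ of mean zero. \qed
\end{thm}

The references treat almost simple groups. The general case follows because $Y$ is the product of the corresponding spaces for the almost simple factors of $\tilde G$.

\begin{proof}[Proof of Proposition \ref{prop:core}]
An \emph{incidence} is a triple $(y,w,b)\in Y\times Q\times\mathcal B$ such that $y$ is the class of $(e(w)^{-1},ka_b)$ for some $k\in\tilde K$. By (b), the pair $(y,b)$ determines $w$ and $k$. To an incidence we attach the point
\begin{equation} \label{eq:incidence}
J_{y,\,ya_{-\bn}}(w)=p(ka_b,ka_{b-\bn})\in Z .
\end{equation}
We measure sets of incidences by counting for each $y$ and integrating over $Y$. In the coordinates $(w,k,b)$, this measure is the product of a measure on $Q$, a Haar measure on $\tilde K$, and counting measure on $\mathcal B$. Let $A$ be its total mass. By Lemma \ref{lem:diagonal}, its image under (\ref{eq:incidence}) is $A\mu$.

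\emph{Step 1: a second moment.} For a cell $c$, let $f_c$ be the indicator function of the image of $c\times\tilde K$ under the map in (b), and let $v_c=\int f_c$. The number of incidences $(y,w,b)$ with given $y$ and with $w\in c$ is
\[
N_c(y)=\sum_{b\in\mathcal B}f_c(ya_b^{-1}).
\]
Its mean is $A_c=(n+1)^Rv_c$, and $\sum_cA_c=A$. By (c) we have $\frac12Am^{-D}\le A_c\le2Am^{-D}$. Now $A$ is a fixed positive multiple of $(n+1)^{2D+1}$ and $m^D=n^{2D}$. Hence $A_c\to\infty$ as $n\to\infty$, uniformly in $c$.

The function $f=f_c-v_c$ is $\tilde K$-invariant and has mean zero, and $\|f\|_2^2\le v_c$. For $b\in\Z^R$, apply Theorem \ref{thm:tau} at a prime $\ell_i$ for which $|b_i|$ is maximal. Translation at the other primes preserves the norm and the invariance at $\ell_i$. We obtain $|\langle a_bf,f\rangle|\le C\theta^{\max|b_i|}v_c$, with $C$ and $\theta<1$ independent of $n$ and $c$. This is summable over $\Z^R$, so for large $n$
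\begin{equation} \label{eq:moment}
\int_YN_c^2\le A_c^2+O(A_c)\le2A_c^2 .
\end{equation}

\emph{Step 2: good incidences.} Call an incidence $(y,w,b)$ with $w\in c$ \emph{good} if
\[
N_c(y)\le16A_c,\qquad y\in B,\qquad ya_{-\bn}\in B .
\]
By (\ref{eq:moment}), the incidences that fail the first condition have measure at most $\sum_c2A_c^2/(16A_c)=A/8$. The $y$ that fail one of the other two conditions have measure at most $1/128$, and $\|\sum_cN_c\|_2\le\sqrt2A$. By Cauchy--Schwarz, their incidences also have measure at most $A/8$. So the good incidences have measure at least $3A/4$.

\emph{Step 3: the choice of $Z'$.} For $Z'\subset Z$, let $N_{Z'}(y)$ be the number of good incidences $(y,w,b)$ whose point lies in $Z'$. Put
\[
\Psi(Z')=\int_Y\max\big(0,N_{Z'}-\tfrac14A\big)-\tfrac14A\mu(Z').
\]
Choose $Z'$ maximising $\Psi$ among the Galois stable subsets of $Z$. We have $\Psi(Z)\ge A/4$ and $\Psi(\emptyset)=0$, so $Z'$ is nonempty. Call $y$ \emph{rich} if $N_{Z'}(y)>A/4$. If $y$ is rich, then $y$ and $y'=ya_{-\bn}$ lie in $B$. Moreover each cell contributes at most $16A_c\le32Am^{-D}$ to $N_{Z'}(y)$, so at least $m^D/128$ cells contribute. Hence $\{w\in Q:J_{y,y'}(w)\in Z'\}$ is $m$-spread.

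Let $O\subset Z'$ be a Galois orbit. Let $O'\subset O$ be the set of its points that are attached to an incidence with $y$ rich. By maximality,
\[
0\le\Psi(Z')-\Psi(Z'\setminus O)\le\int_{y\text{ rich}}N_O-\tfrac14A\mu(O)\le A\mu(O')-\tfrac14A\mu(O).
\]
By Lemma \ref{lem:galois}, all points of $O$ have the same positive mass. So $\#O'\ge\#O/4$.
\end{proof}

\section{Proofs of the main theorems} \label{s:proof}

\subsection{Isomorphisms} \label{ss:aux}

We now prove Proposition \ref{prop:main}, and with it Theorem \ref{thm:main1}. Let $n$ be large, let $m=n^2$, and let $Z'$ be as in Proposition \ref{prop:core}. Put
\[
k=2(d+1)!\,[E:\Q]\,\#Z'.
\]
By (\ref{eq:size}) we have $\log k=O(n)$.

\begin{lem} \label{lem:aux}
Suppose $x_1\ne x_2$. Then there is a form $F\in\Z[t_0,\dots,t_r]$ of degree $k$, with $\log\|F\|=O(kn)$, such that $k\le\min_{p\in Z'}\ord_pF<\infty$.
\end{lem}

\begin{proof}
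Choose $p_0\in Z'$. By Proposition \ref{prop:leaf}, the Zariski closure of the germ of the leaf at $p_0$ has dimension at least $d+1$. Hence some $d+2$ of the coordinates $t_i$ are algebraically independent on the cone over this germ. Let $\Lambda$ be the space of rational forms of degree $k$ in these coordinates. Every nonzero $F\in\Lambda$ has $\ord_{p_0}F<\infty$, and
\[
\dim\Lambda\ge\frac{k^{d+1}}{(d+1)!}=2[E:\Q]\,\#Z'\,k^d .
\]
Consider the linear equations $\partial^IF(p)=0$ on $\Lambda$, for $p\in Z'$ and $|I|<k$. For a given $p$ they express vanishing to order $k$ on a smooth germ of dimension $d$, so they have rank at most $k^d$. As $Z'$ is stable under $\Gal(\Qb/E)$, these equations and their conjugates over $\Q$ cut out a $\Q$-subspace $\Lambda_0\subset\Lambda$ of codimension $\nu\le[E:\Q]\,\#Z'\,k^d$. In particular $\nu\le\dim\Lambda_0$.

In the basis of monomials, each equation has logarithmic height $O(kn)$, by (\ref{eq:derivative}) and Lemma \ref{lem:height}. Taking the exterior product of $\nu$ independent equations shows that $\Lambda_0$ has logarithmic height $O(\nu kn)$. By Siegel's lemma \cite{bombierivaaler}, a nonzero rational subspace $\Lambda_0$ of logarithmic height $H$ contains a nonzero integer vector with entries bounded by $\exp(H/\dim\Lambda_0)$. This vector is the required form.
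\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main}]
Suppose $x_1\ne x_2$. Let $F$ be as in Lemma \ref{lem:aux}, and let $T=\min_{p\in Z'}\ord_pF$. Then $T\ge k$, and $\log T=O(n)$ by Lemma \ref{lem:mult}. Choose a Galois orbit $O\subset Z'$ on which the minimum is attained, and a word $I$ of length $T$ such that $F_I=\partial^IF$ does not vanish on $O$. By (\ref{eq:derivative}) we have $\deg F_I=O(T)$ and $\log\|\sigma(F_I)\|=O(Tn)$ for every $\sigma\colon E\to\CC$. For $p\in O$ put
\[
\beta(p)=\log\frac{|F_I(\hat p)|}{\max_i|t_i(\hat p)|^{\deg F_I}},
\]
where $\hat p$ is any lift of $p$ to $\hat W$. Let $O'\subset O$ be the set of points provided by Proposition \ref{prop:core}. We bound $\beta$ on $O'$ from both sides.

\emph{Lower bound.} Fix $p_1\in O$. Define the analogue of $\beta(p_1)$ at every place of the field $E(p_1)$. By the product formula, the normalised sum of these numbers is $-\deg F_I\cdot\hgt(p_1)$, which is $O(Tn)$ in absolute value. The term at a finite place is at most $0$, because $F_I$ has integral coefficients. The term of a complex embedding is at most $O(Tn)$. The embeddings that extend $E\subset\CC$ correspond to the points of $O$, and each has weight $1/([E:\Q]\,\#O)$. Those corresponding to $O'$ have total weight at least $1/(4[E:\Q])$. Hence there is a point $p\in O'$ with
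\begin{equation} \label{eq:lower}
\beta(p)\ge-O(Tn).
\end{equation}

\emph{Upper bound.} For this $p$ choose $y,y'\in B$ as in Proposition \ref{prop:core}, and $w_0\in Q$ with $J_{y,y'}(w_0)=p$. Let $\hat J=\hat J_{y,y'}$ be the lift from (a), and put $\hat p=\hat J(w_0)$ and $f=F\circ\hat J$. On $\Delta(2\rho)$ we have $|f|\le2^k\|F\|$. The function $f$ vanishes to order at least $T$ at each $w\in Q$ with $J_{y,y'}(w)\in Z'$, and these $w$ form an $m$-spread set. By Proposition \ref{prop:schwarz},
\[
\log\sup_{\Delta(2)}|f|\le-\frac{\varepsilon mT}{2D}+O(Tn).
\]
The map $(z,w)\mapsto z\hat J(w)$ is a submersion at $(1,w_0)$ onto the leaf of $\hat W$ through $\hat p$. Since $B\times B\times Q$ is compact, the vectors $\partial_i(\hat p)$ have preimages of norm $O(1)$ under its differential. The pullback of $F$ is $z^kf(w)$, which vanishes to order $T$ at $(1,w_0)$. Therefore $F_I(\hat p)$ equals the $T$-th derivative of $f$ at $w_0$, evaluated on $T$ vectors of norm $O(1)$. Cauchy's inequalities bound this by $(O(T))^T\sup_{\Delta(2)}|f|$. As $\log T=O(n)$ and $\max_i|t_i(\hat p)|\ge1$, we obtain
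\begin{equation} \label{eq:upper}
\beta(p)\le-\frac{\varepsilon n^2T}{2D}+O(Tn).
\end{equation}
For large $n$, the bounds (\ref{eq:lower}) and (\ref{eq:upper}) contradict each other. Hence $x_1=x_2$.
\end{proof}

\subsection{Classes}

\begin{thm} \label{thm:main2}
Let $(G,X)$ be an adjoint Shimura datum and let $x\in X$ be algebraic. Then the de Rham--Betti classes in $\g$ are exactly the Hodge classes.
\end{thm}

\begin{proof}
By Theorem \ref{thm:main1}, an element $q\in G(\Q)$ commutes with $x(\mathbb S)$ if and only if $\Ad(q)$ preserves $\g_\dR(x)$.

Let $v$ be a de Rham--Betti class, and let $c$ be a period point. By (\ref{eq:period}), $\Ad(c)^{-1}v$ lies in $\g_{\Qb}$. It is conjugate to $v$ under $G(\CC)$, hence under $G(\Qb)$. We may thus choose $c$ in the stabiliser $G_v$ of $v$. Let $H$ be the identity component of the centraliser of $G_v$ in $G$. This is a $\Q$-group whose Lie algebra contains $v$. Each $q\in H(\Q)$ commutes with $c$, so it preserves $\Ad(c)\g_{\Qb}$, so it commutes with $x(\mathbb S)$. As $H(\Q)$ is Zariski dense in $H$, it follows that $x(\mathbb S)$ fixes $v$. Thus $v$ is a Hodge class.

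Conversely, let $v$ be a Hodge class, and now let $H$ be the identity component of the centraliser of the Mumford--Tate group of $x$. Then $\Ad(H(\Q))$ preserves $\g_\dR(x)$. So does its linear span, which contains $\ad(v)$. By (\ref{eq:period}), $\ad(\Ad(c)^{-1}v)$ is defined over $\Qb$. Since $\ad$ is injective, $\Ad(c)^{-1}v\in\g_{\Qb}$, which means that $v\in\g_\dR(x)$.
\end{proof}

\begin{cor} \label{cor:special}
An algebraic point $x$ is special if and only if the de Rham--Betti classes in $\g$ contain a Cartan subalgebra.
\end{cor}

\begin{proof}
The point $x$ is special if and only if it factors through a maximal $\Q$-torus of $G$. This happens if and only if the Lie algebra of such a torus consists of Hodge classes.
\end{proof}

\subsection{Products}

The \emph{de Rham--Betti group} of an algebraic point $x$ is the smallest $\Q$-subgroup of $G$ that contains a period point of $x$. It exists: if $V$ is the Zariski closure over $\Qb$ of a period point, it is the $\Q$-subgroup generated by $V\cdot V^{-1}$. The period conjecture predicts that it equals the Mumford--Tate group. The following is an analogue, for adjoint groups, of Commelin's theorem on the Mumford--Tate conjecture for products \cite{commelin}.

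\begin{cor} \label{cor:product}
Let $(G,X)$ be a product of $\Q$-simple adjoint Shimura data $(G_i,X_i)$, and let $x=(x_i)_i$ be an algebraic point with Mumford--Tate group $G$. If each $x_i$ has de Rham--Betti group $G_i$, then $x$ has de Rham--Betti group $G$.
\end{cor}

\begin{proof}
Let $H$ be the de Rham--Betti group of $x$, and let $(c_i)_i\in H(\CC)$ be a period point. By functoriality $c_i$ is a period point of $x_i$, so $H$ surjects onto $G_i$. Let $i\ne j$. By Goursat's lemma, the image of $H$ in $G_i\times G_j$ is either the whole group or the graph of an isomorphism $\alpha$ over $\Q$. In the second case $c_j=\alpha(c_i)$, so $\alpha$ respects the de Rham structures by (\ref{eq:period}). Theorem \ref{thm:main1} then gives $x_j=\alpha\circ x_i$, which contradicts the hypothesis on the Mumford--Tate group. So $H$ surjects onto every $G_i\times G_j$. Since the $G_i$ are semisimple, Ribet's lemma \cite[\S5.2]{ribet} gives $H=G$.
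\end{proof}

\begin{rem}
We do not prove the de Rham--Betti conjecture for arbitrary representations of $G$. Theorem \ref{thm:main2} shows that the de Rham--Betti group of a Hodge generic algebraic point has finite centraliser, but not that it is all of $G$. The argument also needs $\alpha$ to have rational coefficients on the Betti side, because $\tilde G(\Q)$ has to act diagonally. In particular, it does not extend the theorem of Cohen \cite{cohen} and Shiga--Wolfart \cite{shigawolfart} to Shimura varieties that are not of abelian type.
\end{rem}

\begin{thebibliography}{99}
\bibitem{andre} Yves Andr\'e. \emph{Une introduction aux motifs}. Panoramas et Synth\`eses 17. Soci\'et\'e Math\'ematique de France, 2004.
\bibitem{bailyborel} Walter Baily and Armand Borel. Compactification of arithmetic quotients of bounded symmetric domains. \emph{Annals of Mathematics}, 84:442--528, 1966.
\bibitem{bdgp} Katia Barr\'e-Sirieix, Guy Diaz, Fran\c{c}ois Gramain, and Georges Philibert. Une preuve de la conjecture de Mahler--Manin. \emph{Inventiones mathematicae}, 124:1--9, 1996.
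\bibitem{bsy} Gal Binyamini, Harry Schmidt, and Andrei Yafaev. Lower bounds for Galois orbits of special points on Shimura varieties: a point-counting approach. \emph{Mathematische Annalen}, 385:961--973, 2023.
\bibitem{bombieri} Enrico Bombieri. Algebraic values of meromorphic maps. \emph{Inventiones mathematicae}, 10:267--287, 1970.
\bibitem{bombierilang} Enrico Bombieri and Serge Lang. Analytic subgroups of group varieties. \emph{Inventiones mathematicae}, 11:1--14, 1970.
\bibitem{bombierivaaler} Enrico Bombieri and Jeffrey Vaaler. On Siegel's lemma. \emph{Inventiones mathematicae}, 73:11--32, 1983.
\bibitem{bost} Jean-Beno\^{\i}t Bost. Algebraic leaves of algebraic foliations over number fields. \emph{Publications Math\'ematiques de l'IH\'ES}, 93:161--221, 2001.
\bibitem{bostcharles} Jean-Beno\^{\i}t Bost and Fran\c{c}ois Charles. Some remarks concerning the Grothendieck period conjecture. \emph{Journal f\"ur die reine und angewandte Mathematik}, 714:175--208, 2016.
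\bibitem{brudnyi} Yuri Brudnyi and Michael Ganzburg. On an extremal problem for polynomials in $n$ variables. \emph{Mathematics of the USSR--Izvestiya}, 7:345--356, 1973.
\bibitem{clozel} Laurent Clozel. D\'emonstration de la conjecture $\tau$. \emph{Inventiones mathematicae}, 151:297--328, 2003.
\bibitem{cohen} Paula Cohen. Humbert surfaces and transcendence properties of automorphic functions. \emph{Rocky Mountain Journal of Mathematics}, 26:987--1001, 1996.
\bibitem{commelin} Johan Commelin. The Mumford--Tate conjecture for products of abelian varieties. \emph{Algebraic Geometry}, 6:650--677, 2019.
\bibitem{chh} Michael Cowling, Uffe Haagerup, and Roger Howe. Almost $L^2$ matrix coefficients. \emph{Journal f\"ur die reine und angewandte Mathematik}, 387:97--110, 1988.
\bibitem{deligne1970} Pierre Deligne. \emph{\'Equations diff\'erentielles \`a points singuliers r\'eguliers}. Lecture Notes in Mathematics 163. Springer, 1970.
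\bibitem{deligne1979} Pierre Deligne. Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques. In \emph{Proceedings of Symposia in Pure Mathematics} 33, part 2, pp.~247--289. American Mathematical Society, 1979.
\bibitem{emmv} Manfred Einsiedler, Gregory Margulis, Amir Mohammadi, and Akshay Venkatesh. Effective equidistribution and property $(\tau)$. \emph{Journal of the American Mathematical Society}, 33:223--289, 2020.
\bibitem{gabrielov} Andrei Gabrielov. Multiplicities of zeroes of polynomials on trajectories of polynomial vector fields and bounds on degree of nonholonomy. \emph{Mathematical Research Letters}, 2:437--451, 1995.
\bibitem{harris} Michael Harris. Arithmetic vector bundles and automorphic forms on Shimura varieties I. \emph{Inventiones mathematicae}, 82:151--189, 1985.
\bibitem{ksv} Tobias Kreutz, Mingmin Shen, and Charles Vial. De Rham--Betti classes with coefficients. arXiv:2206.08618.
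\bibitem{milne} James S. Milne. Canonical models of (mixed) Shimura varieties and automorphic vector bundles. In \emph{Automorphic forms, Shimura varieties, and $L$-functions}, vol.~I, pp.~283--414. Academic Press, 1990.
\bibitem{moreau} Jean-Charles Moreau. Lemmes de Schwarz en plusieurs variables et ensembles alg\'ebriques. In \emph{S\'eminaire Pierre Lelong--Henri Skoda}, Lecture Notes in Mathematics 822. Springer, 1980.
\bibitem{ot} Takeo Ohsawa and Kensh\=o Takegoshi. On the extension of $L^2$ holomorphic functions. \emph{Mathematische Zeitschrift}, 195:197--204, 1987.
\bibitem{ribet} Kenneth Ribet. Galois action on division points of abelian varieties with real multiplications. \emph{American Journal of Mathematics}, 98:751--804, 1976.
\bibitem{schmid} Wilfried Schmid. Variation of Hodge structure: the singularities of the period mapping. \emph{Inventiones mathematicae}, 22:211--319, 1973.
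\bibitem{schneider} Theodor Schneider. Zur Theorie der Abelschen Funktionen und Integrale. \emph{Journal f\"ur die reine und angewandte Mathematik}, 183:110--128, 1941.
\bibitem{shigawolfart} Hironori Shiga and J\"urgen Wolfart. Criteria for complex multiplication and transcendence properties of automorphic functions. \emph{Journal f\"ur die reine und angewandte Mathematik}, 463:1--25, 1995.
\bibitem{waldschmidt} Michel Waldschmidt. \emph{Nombres transcendants et groupes alg\'ebriques}. Ast\'erisque 69--70. Soci\'et\'e Math\'ematique de France, 1979.
\bibitem{wongkew} Richard Wongkew. Volumes of tubular neighbourhoods of real algebraic varieties. \emph{Pacific Journal of Mathematics}, 159:177--184, 1993.
\bibitem{wustholz} Gisbert W\"ustholz. Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen. \emph{Annals of Mathematics}, 129:501--517, 1989.
\end{thebibliography}

\end{document}
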